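\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{frem}[thm]{Final Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cP{\mathcal P}
\def\St{\mathrm{St}}

\title{The size of the homology of curve complexes and the top cohomology
of congruence subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$, and let $Mod_g$ be its
{\em mapping class group}. The {\em curve complex} $\mathcal C(S)$ has a vertex for each
isotopy class of essential simple closed curves on $S$, and a simplex for each set of
classes having disjoint representatives.

This complex does for $Mod_g$ what the Tits building does for an arithmetic group such as
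$SL(n,\Z)$. The building has the homotopy type of an infinite bouquet of spheres, and by
Borel and Serre \cite{bos} its homology, the Steinberg module, is the dualizing module of
the torsion-free subgroups of finite index. Harer \cite{ha} proved that $\mathcal C(S)$ has
the homotopy type of a bouquet of $(2g-2)$-spheres, and that $Mod_g$ is a virtual duality
group of dimension $4g-5$ whose dualizing module is the homology of this bouquet. Ivanov
and Ji completed the analogy as follows (\cite{ij}, Theorems 1.4 and 1.5).

\begin{thm}\label{infinite}
The number of spheres in the bouquet is infinite, and $Mod_g$ is not a virtual Poincar\'e
duality group.
\end{thm}

To say how large an infinite bouquet is, one has to use the group action. For $SL(n,\Z)$
this is done by taking coinvariants under congruence subgroups, as in the work of Lee and
Szczarba \cite{ls}. In our situation, put
$$\St=\widetilde H_{2g-2}(\mathcal C(S);\Q),$$
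and let $Mod_g(\ell)$ be the kernel of the action of $Mod_g$ on $H_1(S;\Z/\ell)$. Its index is
$$s_g(\ell)=|Sp(2g,\Z/\ell)|=\ell^{2g^2+g}\prod_{p\mid \ell}\ \prod_{i=1}^g(1-p^{-2i}).$$
The subject of this paper is the number
\begin{equation}\label{def-t}
t_g(\ell)=\dim \St_{Mod_g(\ell)}=\dim H^{4g-5}(Mod_g(\ell);\Q),
\end{equation}
where the second equality is Harer's duality. It counts the spheres which remain
independent after translates under $Mod_g(\ell)$ are identified.

Broaddus \cite{bro} showed that $\St$ is a cyclic $Mod_g$-module. Church, Farb and Putman
\cite{cfp}, and independently Morita, Sakasai and Suzuki \cite{mss}, showed that
$t_g(1)=0$. The best lower bound known to us is due to Fullarton and Putman (\cite{fp},
Theorem A); it was extended to surfaces with punctures and boundary in \cite{bbp}. Together
with the theorem of Broaddus it gives the following.

\begin{thm}\label{known}
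If $p$ is a prime dividing $\ell$, then
$$\frac{s_g(p)}{g\,(p^{2g}-1)}\ \leq\ t_g(\ell)\ \leq\ s_g(\ell).$$
\end{thm}

For $\ell=p$ the two sides differ by a factor of order $p^{2g}$, and along the powers of a
fixed prime the left side does not grow at all. Fullarton and Putman remark that they do
not expect their bound to be sharp. Our first result shows that the true order of growth
is that of the index.

\begin{thm}\label{explicit}
Let $F_g=\frac{1}{2g+1}\binom{3g}{g}$. For all $g\geq 2$ and $\ell\geq 3$,
$$t_g(\ell)\ \geq\ \frac{s_g(\ell)}{g\,F_g}\left(\frac1{12}+\frac1{s_1(\ell)}\right)^{g}
\ >\ \frac{s_g(\ell)}{81^{g}}.$$
\end{thm}

In every genus this exceeds the lower bound of Theorem \ref{known} at all levels
$\ell\geq 3$ other than $3$, $5$, $7$; see Remark \ref{compare}. Our main result gives the
exact asymptotics.

\begin{thm}\label{limit}
For every $g\geq 2$,
$$\lim_{\ell\to\infty}\frac{t_g(\ell)}{s_g(\ell)}\ =\ c_g,\qquad\text{where}\quad
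c_g=\frac{\bigl(1+\sqrt{7/5}\,\bigr)^g+\bigl(1-\sqrt{7/5}\,\bigr)^g}{g\cdot 24^g}.$$
\end{thm}

The limit is taken over all integers $\ell$. The number $c_g$ is the coefficient of $x^g$ in
$$-\log\Bigl(1-\frac{x}{12}-\frac{x^2}{1440}\Bigr),$$
so that $c_2=1/240$ and $c_3=13/51840$. Here $-1/12$ and $-1/1440$ are the Euler
characteristics of $SL(2,\Z)$ and $Sp(4,\Z)$. The proof shows that, up to an error of lower
order, the top cohomology of $Mod_g(\ell)$ is assembled from the middle cohomology of the
congruence subgroups of these two groups.

Theorem \ref{infinite} says that $\St$ is not finitely generated over the trivial subgroup
of $Mod_g$. Theorem \ref{explicit} leads to the following stronger statement.

\begin{thm}\label{subgroups}
Let $\Gamma$ be any subgroup of $Mod_g$, and suppose that $\St$ is spanned by the
$\Gamma$-orbits of $m$ elements. Then for every $\ell\geq 3$ the image of $\Gamma$ in
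$Sp(2g,\Z/\ell)$ has index less than $81^g m$. In particular, the image of $\Gamma$ in
$Sp(2g,\Z)$ is Zariski dense.
\end{thm}

The proofs take place in the moduli space of curves of compact type. For Theorem
\ref{explicit} we degenerate cells of real hyperelliptic curves to trees of elliptic curves.
These cells are associahedra. Their use is suggested by the description of the generator
of $\St$ due to Broaddus \cite{bro}, Birman, Broaddus and Menasco \cite{bbm}, and Irmer
\cite{ir}, although we do not need their results.

For Theorem \ref{limit} we use the spectral sequence of the boundary divisor and its
weights. This method goes back to Deligne \cite{de}, and has been applied to moduli of
curves in \cite{cgp} and in many other papers. To show that most terms of the spectral
sequence are small, we adapt Gromov's vanishing argument for K\"ahler hyperbolic manifolds
\cite{gr}, combining it with L\"uck approximation and the decomposition theorem. For related
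work on perverse sheaves and coverings see \cite{ar}, \cite{ey}. The closest precedent for
this step is due to Reinecke \cite{re}, who combined an estimate for the fibres of the
Torelli map with perfectoid methods to prove vanishing theorems modulo $p$ at level
$p^\infty$. Lemma \ref{fibres} below is his estimate with marked points added.

\section{Preliminaries}

Varieties are complex, (co)homology has rational coefficients unless others are indicated,
and $\ell\geq 3$.

A {\em symplectic module of genus} $h$ is a free $\Z/\ell$-module $V$ of rank $2h$ with a
unimodular alternating form. A {\em plane} is a symplectic module of genus $1$. A
{\em decomposition} of $V$ is an orthogonal direct sum decomposition into symplectic
modules. Since symplectic modules of the same genus are isometric, the number of ordered
decompositions of $V$ with summands of genera $h_1,\ldots,h_k$ is
\begin{equation}\label{count}
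\frac{s_h(\ell)}{s_{h_1}(\ell)\cdots s_{h_k}(\ell)},\qquad\text{where } s_0(\ell)=1.
\end{equation}

A stable curve $C$ is of {\em compact type} if its dual graph is a tree. A {\em level
structure} on such a curve is an isometry $H_1(C;\Z/\ell)\to V$. For $2h-2+n>0$, let
$X_n(V)$ be the moduli space of stable $n$-pointed curves of compact type with level
structure. As $\ell\geq3$, these objects have no nontrivial automorphisms, and $X_n(V)$ is a
smooth quasi-projective variety of dimension $3h-3+n$. For $V=0$ it is
$\overline{\mathcal M}_{0,n}$. For $h\geq 1$, let $A(V)$ be the moduli space of principally
polarized abelian varieties with level structure, that is, the quotient of the Siegel space
by the principal congruence subgroup of level $\ell$ in $Sp(2h,\Z)$. The Jacobian defines the
{\em Torelli map}
$$\tau: X_n(V)\longrightarrow A(V),$$
which is proper. It is an isomorphism for $(h,n)=(1,1)$ and $(2,0)$. Hence for $h=1,2$ and
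any $n$ it is a composition of universal curves; in particular it is flat and surjective,
and its general fibre is irreducible.

For $h\geq 2$, let $M(V)\subset X_0(V)$ be the locus of smooth curves; for $h=1$, put
$M(V)=A(V)$. Let
$$B(V)=H^{BM}_{2h-1}(M(V))=H_c^{2h-1}(M(V))^*,$$
where $H^{BM}$ is Borel--Moore homology. If $V$ has genus $g\geq2$, then $M(V)$ is the
quotient of the Teichm\"uller space by $Mod_g(\ell)$. It is an oriented aspherical manifold
of dimension $6g-6$, so that (\ref{def-t}) and Poincar\'e duality give
\begin{equation}\label{duality}
t_g(\ell)=\dim H_c^{2g-1}(M(V))=\dim B(V).
\end{equation}

We next recall the structure of $X_0(V)\setminus M(V)$. A {\em $V$-tree} is a finite tree $T$
together with a decomposition $V=\bigoplus V_v$ indexed by its vertices, such that the
valence $n(v)$ is at least $3$ whenever $V_v=0$. We consider $V$-trees up to isomorphism.
Each edge determines an unordered decomposition of $V$ into two nonzero summands, and
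different edges determine different decompositions. The curves having a node with a given
decomposition form a smooth divisor. These divisors cross normally, and their nonempty
$q$-fold intersections are the varieties
$$X_T=\prod_v X_{n(v)}(V_v),$$
where $T$ is a $V$-tree with $q$ edges. Write $\det T$ for the top exterior power of the
vector space spanned by the edges of $T$. The extension by zero of the constant sheaf on
$M(V)$ is resolved by the constant sheaves on the $X_T$. This gives a spectral sequence of
mixed Hodge structures (see \cite{de}, \cite{pe})
\begin{equation}\label{ss}
E_1^{q,p}=\bigoplus_{T\text{ with $q$ edges}} H_c^p(X_T)\otimes\det T
\ \Longrightarrow\ H_c^{p+q}(M(V)).
\end{equation}
The differential $d_1$ sends $\alpha\otimes\omega$ to the sum of the classes
$\alpha|_{X_{T'}}\otimes (e\wedge\omega)$ over the pairs $(T',e)$ for which the contraction
$T'/e$ equals $T$.

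We will use two general theorems. The first is L\"uck's approximation theorem \cite{lu}.
For sequences which are not nested, it is a special case of the approximation theorem of
Elek and Szab\'o \cite{es}.

\begin{thm}\label{luck}
Let $G$ be a finitely generated group, and let $G_j$ be normal subgroups of finite index such
that each nontrivial element belongs to only finitely many of them. Let $\Phi$ be a matrix
over $\Z G$, and let $\Phi_j$ be the linear map it induces between sums of copies of
$\C[G/G_j]$. Then $\dim\ker\Phi_j/[G:G_j]$ converges to the von Neumann dimension of the kernel
of the operator induced by $\Phi$ between sums of copies of $L^2(G)$.
\end{thm}

The second combines the decomposition theorem with the hard Lefschetz theorem (\cite{bbd},
6.2.5 and 6.2.10).

\begin{thm}\label{bbd}
Let $f:Z\to Z'$ be a morphism of projective varieties, where $Z$ has only finite quotient
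singularities. Then $Rf_*\Q\cong\bigoplus_i\cP_i[-i]$ with semisimple perverse sheaves
$\cP_i$. If $\lambda$ is an ample class on $Z'$, then
$\lambda^j:H^{-j}(Z',\cP_i)\to H^{j}(Z',\cP_i)$ is an isomorphism for all $i$ and all $j\geq0$.
\end{thm}

The size of the fibres of the Torelli map is controlled by the following estimate
(compare \cite{re}).

\begin{lem}\label{fibres}
Let $V$ have genus $h\geq1$, and put $N=\dim X_n(V)$. Let $\delta$ be the dimension of the
variety of pairs of points of $X_n(V)$ with isomorphic polarized Jacobians. Then
$$2N-\delta\geq 3h-\lfloor h/2\rfloor-2.$$
The right side equals $2h-1$ for $h=1,2$, and is at least $2h$ for $h\geq 3$.
\end{lem}

\noindent{\em Proof.} Stratify $X_n(V)$ by topological type. Let $Y'$ be a stratum whose
curves have $k$ components of positive genus, $k_1$ of them of genus $1$. Then
$\dim Y'\leq N-(k-1)$. These components, with their special points forgotten, depend on
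$\mu=3h-3k+k_1$ moduli. By the Torelli theorem and the uniqueness of the decomposition of a
principally polarized abelian variety into indecomposable factors, the polarized Jacobian
determines these components. So the points of $Y'$ with a given Jacobian form a set of
dimension at most $\dim Y'-\mu$, and any curve with the same Jacobian has the same number
$k$. Therefore the pairs whose second member is in $Y'$ form a set of dimension at most
$$2N-2(k-1)-\mu=2N-\bigl(3h-(k-k_1)-2\bigr).$$
Finally, $k-k_1\leq\lfloor h/2\rfloor$. $\Box$\\

The next proposition is the main tool in the proof of Theorem \ref{limit}.

\begin{prop}\label{vanishing}
Fix $h\geq1$ and $n\geq 0$ with $2h-2+n>0$. Let $Y_\ell=X_n(V)$ and $A_\ell=A(V)$, where
$V=(\Z/\ell)^{2h}$. Call a vector space depending on $\ell$ {\em small} if its dimension is
$o(s_h(\ell))$ as $\ell\to\infty$.
\begin{enumerate}
\item The space $H_c^k(Y_\ell)$ has dimension $O(s_h(\ell))$, and its weight graded pieces
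of weight different from $k$ are small.
\item The space $H_c^k(Y_\ell)$ is small for $k<2h-1$, and also for $k=2h-1$ if $h\geq3$.
\item Let $h=1$ or $2$. Then $\tau^*:H_c^*(A_\ell)\to H_c^*(Y_\ell)$ is injective, and its
cokernel in degree $2h-1$ is small. The space $H_c^k(A_\ell)$ is small for $k\neq 2h-1$, and
$$\lim_{\ell\to\infty}\frac{\dim H_c^{2h-1}(A_\ell)}{s_h(\ell)}=a_h,\qquad\text{where}\quad
a_1=\frac1{12},\quad a_2=\frac1{1440}.$$
\end{enumerate}
\end{prop}

\noindent{\em Proof.} The coverings $Y_{3\ell}\to Y_\ell$ and $A_{3\ell}\to A_\ell$ are Galois
with the same group, whose order $s_h(3\ell)/s_h(\ell)$ is bounded. The cohomology at level
$\ell$ is the invariant part of the cohomology at level $3\ell$. So in proving upper bounds
on dimensions we may assume that $3$ divides $\ell$. Let $G_\ell\subset G$ be the principal
congruence subgroups of $Sp(2h,\Z)$ of levels $\ell$ and $3$. Then $Y_\ell$ is a Galois
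covering of the fixed variety $Y=Y_3$ with group $G/G_\ell$. Since $Y$ has the homotopy type
of a finite complex, the Betti numbers of $Y_\ell$ are $O(s_h(\ell))$, and by Poincar\'e
duality so are those with compact supports.

Let $A^*$ be the Satake compactification of $A_3$. A power of the determinant of the Hodge
bundle extends to an ample line bundle on $A^*$ \cite{bb}. We write $\lambda$ for its first
Chern class and for all pullbacks of this class.\\

\noindent{\em Step 1: the boundary is small.} Choose a smooth projective compactification
$\overline Y$ of $Y$ such that $D=\overline Y\setminus Y$ is a simple normal crossing divisor
and $\tau$ extends to a morphism $\overline Y\to A^*$. The monodromy $\gamma_i\in G$ around
each component $D_i$ of $D$ is nontrivial. Otherwise the period map on a small punctured disc
transverse to $D_i$ would extend to a map of the whole disc into $A_3$, by the removable
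singularity theorem \cite{gri}, and this would contradict the properness of $\tau$. Since $G$ is
torsion-free, $\gamma_i$ has infinite order. Hence its order $o_i(\ell)$ in $G/G_\ell$ tends
to infinity with $\ell$.

Let $\overline Y_\ell$ be the normalization of $\overline Y$ in $Y_\ell$. By Abhyankar's lemma
it is a projective variety with finite quotient singularities, so $H^k(\overline Y_\ell)$ is
pure of weight $k$. Triangulate $\overline Y$ so that the $D_i$ are subcomplexes. Over an open
simplex contained in $D_i$, the map $\overline Y_\ell\to\overline Y$ is a trivial covering
with at most $[G:G_\ell]/o_i(\ell)$ sheets. Thus $\overline Y_\ell\setminus Y_\ell$ is made of
$o(s_h(\ell))$ cells, and its cohomology is small. Consequently the map
\begin{equation}\label{interior}
H_c^k(Y_\ell)\longrightarrow H^k(\overline Y_\ell)
\end{equation}
has small kernel and cokernel. This proves (1).\\

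\noindent{\em Step 2: multiplication by $\lambda$ has small image.} On $A_3$, the class
$\lambda$ is represented by a multiple of the invariant K\"ahler form of the Siegel space.
The integrals of this form over geodesic triangles are bounded \cite{dt}. So
$\lambda\in H^2(G;\R)$ is represented by a bounded homogeneous cocycle $b:G^3\to\R$.

Let $L$ be a finite simplicial complex with ordered vertices which is homotopy equivalent to
$Y$. Let $\widetilde L$ be its $G$-covering, and let $c$ be an integral simplicial cocycle on
$L$ representing $\lambda$. Choose an equivariant map $\phi$ from the vertices of
$\widetilde L$ to $G$. The lift of $c$ differs from $\phi^*b$ by the coboundary of an
invariant, and hence bounded, cochain. Moreover, $\phi^*b$ is the coboundary of the bounded
cochain $(v,w)\mapsto b(1,\phi(v),\phi(w))$. Therefore $c=d\eta$ on $\widetilde L$, with
$\eta$ bounded.

Let $d^k$ be the coboundary operator on $k$-cochains. For a $k$-cochain $x$ and a
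$(k+1)$-cochain $y$, put
$$\Phi(x,y)=(dx,\ c\cup x+dy).$$
The operators $d^k$, $d^{k+1}$ and $\Phi$ are given by matrices over $\Z G$. On the finite
complex $G_\ell\backslash\widetilde L$, the projection $(x,y)\mapsto x$ maps $\ker\Phi$ onto
the space of cocycles whose class is killed by $\lambda$, with kernel $\ker d^{k+1}$. So the
rank of $\lambda:H^k(Y_\ell)\to H^{k+2}(Y_\ell)$ equals
\begin{equation}\label{rank}
\dim\ker d^k+\dim\ker d^{k+1}-\dim\ker\Phi.
\end{equation}
For square-summable cochains on $\widetilde L$, the same projection maps $\ker\Phi$ onto all
of $\ker d^k$, since one can take $y=-\eta\cup x$. Hence the expression (\ref{rank}) formed
with von Neumann dimensions is zero. By Theorem \ref{luck}, the image of $\lambda$ on
$H^*(Y_\ell)$ is small. By Poincar\'e duality the same holds on $H_c^*(Y_\ell)$, and by
(\ref{interior}) it holds on $H^*(\overline Y_\ell)$.\\

\noindent{\em Step 3: hard Lefschetz.} Apply Theorem \ref{bbd} to the composition
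$f:\overline Y_\ell\to\overline Y\to A^*$. Since $\tau$ is proper, $f^{-1}(A_3)=Y_\ell$. So
(\ref{interior}) is the direct sum over $i$ of the maps
$$H_c^{k-i}(A_3,\cP_i)\longrightarrow H^{k-i}(A^*,\cP_i).$$
Multiplication by $\lambda$ preserves the summands. By Step 2 and the hard Lefschetz
isomorphism, $H^j(A^*,\cP_i)$ is small for $j\neq0$. By Step 1, so is $H_c^j(A_3,\cP_i)$.
The number of nonzero summands is bounded independently of $\ell$, and therefore
\begin{equation}\label{perverse}
\dim H_c^k(Y_\ell)=\dim H_c^0(A_3,\cP_k)+o(s_h(\ell)).
\end{equation}

From now on we restrict all sheaves to $A_3$. Let $N$ and $\delta$ be as in Lemma
\ref{fibres}. The stalks of $R^jf_*\Q$ vanish wherever the fibre has dimension less than
$j/2$, so its support has dimension at most $\delta-j$. This means that $\cP_i=0$ for
$i>\delta$. The sheaves $\cP_i$ and $\cP_{2N-i}$ are Verdier dual, so $\cP_i=0$ also for
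$i<2N-\delta$. Now (2) follows from (\ref{perverse}) and Lemma \ref{fibres}.\\

\noindent{\em Step 4: genus $1$ and $2$.} Here $e=\dim A_\ell$ equals $2h-1$, and all fibres
of $\tau$ have dimension $m=N-e$. The map $\tau^*$ is injective, because multiplication by the
$m$-th power of an ample class followed by $\tau_*$ is a left inverse up to a nonzero factor.

A simple summand of $\cP_{e+2m}$ with support $Z$ contributes a nonzero summand to
$R^{e+2m-\dim Z}f_*\Q$. Since $R^jf_*\Q=0$ for $j>2m$, we must have $Z=A_3$. Thus
$\cP_{e+2m}$ is the intermediate extension of its restriction to a small dense open set.
There it equals $(R^{2m}f_*\Q)[e]\cong\pi_*\Q[e]$, where $\pi:A_\ell\to A_3$ is the covering,
because the general fibre of $\tau$ is irreducible. Hence $\cP_{e+2m}\cong\pi_*\Q[e]$, and by
duality $\cP_e\cong\pi_*\Q[e]$. So (\ref{perverse}) becomes
$$\dim H_c^e(Y_\ell)=\dim H_c^e(A_\ell)+o(s_h(\ell)),$$
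which shows that the cokernel of $\tau^*$ in degree $e$ is small.

When $m=0$ we have $Y_\ell=A_\ell$ and $\cP_i=0$ for $i\neq e$. So $H_c^k(A_\ell)$ is small
for $k\neq e$. As explained at the beginning, this holds without the assumption that $3$
divides $\ell$. Finally, Harder's formula \cite{har} gives
$$\chi(A_\ell)=s_h(\ell)\prod_{i=1}^h\zeta(1-2i)=-a_h\,s_h(\ell),$$
and the last assertion follows. $\Box$\\

We also need a fact about trees, which is a version of Arnold's computation \cite{arn} of
the top cohomology of the pure braid group. For $k\geq1$, let $C^0_k$ be the direct sum of
the lines $\det T$ over all trees $T$ with vertex set $\{1,\ldots,k\}$. Let $C^1_k$ be the
same sum over all trees $T'$ with vertex set $\{0,1,\ldots,k\}$ in which $0$ has valence at
least $3$. Contracting an edge $e=\{0,i\}$ of $T'$ to the vertex $i$ gives a tree $T'/e$ of
the first kind. Define $\partial:C^0_k\to C^1_k$ by sending $\omega\in\det T$ to the sum of the
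elements $e\wedge\omega\in\det T'$ over all such pairs $(T',e)$ with $T'/e=T$.

\begin{lem}\label{trees}
The kernel of $\partial$ has dimension $(k-1)!$.
\end{lem}

\noindent{\em Proof.} We compute the cokernel of the transpose. It is the quotient of $C^0_k$
by one relation for each $T'$, namely $\sum_{e\ni 0}\omega_e=0$, where a fixed generator of
$\det T'$ is written as $e\wedge\omega_e$ with $\omega_e\in\det(T'/e)$.

Take $1$ as the root of every tree. Suppose that a vertex $a$ of $T$ has two children $b$ and
$c$. Replace the edges $ab$, $ac$ by $0a$, $0b$, $0c$. The relation of the resulting tree
expresses $T$ in terms of two trees in which the sum of the distances to the root is larger.
It follows that the quotient is spanned by the $(k-1)!$ paths starting at $1$.

To see that these are independent, put $z_1=0$, and associate to an edge $ij$ the form
$d\log(z_i-z_j)$. Taking exterior products sends a generator of $\det T$ to
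$$\pm\,\frac{dz_2\wedge\cdots\wedge dz_k}{\prod_{ij\in T}(z_i-z_j)}.$$
The analogous form for $T'$ has the additional variable $z_0$. As a form in $z_0$, it is
regular at infinity, since $0$ has valence at least $2$. It has a simple pole at $z_i$ for each
edge $e=\{0,i\}$, and the residue there is the form associated to $\omega_e$. By the residue
theorem, our forms satisfy all the relations. The forms of the paths starting at $1$ are
linearly independent by induction on $k$: the residue along $z_j=z_1$ kills the paths whose
second vertex is not $j$, and contracts the first edge of the others. $\Box$

\section{Proofs of Theorems \ref{explicit}, \ref{limit}, and \ref{subgroups}}

We begin by constructing the cycles used for Theorem \ref{explicit}. Neither the
construction nor the proof of that theorem depends on Proposition \ref{vanishing}.

For $h\geq1$, let $K_h$ be the space of configurations of distinct points
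$x_1,\ldots,x_{2h+2}$ lying in this cyclic order on the real projective line, up to projective
equivalence. It is an open cell of dimension $2h-1$. Its closure in
$\overline{\mathcal M}_{0,2h+2}$ is the associahedron (see \cite{dev}), whose faces correspond
to the dissections of a $(2h+2)$-gon by non-crossing diagonals. The sides of the polygon stand
for the points $x_i$, and its vertex $i$ stands for the arc from $x_i$ to $x_{i+1}$. On the face of
a dissection, the rational curve has a component for each piece and a node for each diagonal.

Call a diagonal {\em odd} if it cuts off an odd number of sides. Let $\widehat K_h$ be the
union of $K_h$ and of the open faces all of whose diagonals are odd. Such a face is a product
$\prod K_{h_j}$, with one factor for each piece, the piece being a $(2h_j+2)$-gon. Among these
dissections are the {\em quadrangulations}, that is, the dissections into $h$ quadrilaterals.
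Their number is the Fuss--Catalan number $F_h$. For $h\geq 2$, an {\em ear} is a quadrilateral
cut off by a single diagonal.

Normalizing three of the points, with $x_{2h+2}=\infty$, we get the family of curves
$y^2=\prod_{i\leq 2h+1}(x-x_i)$ of genus $h$ over $K_h$. Since $K_h$ is contractible, a level
structure on one fibre determines a map
$$\kappa:K_h\longrightarrow M(V).$$
We call such a map a {\em $V$-cell}. The preimage of the arc $i$ is a simple closed curve. Let
$c_i\in V$ be its class, defined up to sign. The intersection number of $c_i$ and $c_j$ is
$\pm1$ if the vertices $i$ and $j$ are adjacent, and is $0$ otherwise.

\begin{lem}\label{cells}
Let $V$ have genus $h\geq 1$.
\begin{enumerate}
\item Every $V$-cell $\kappa$ is proper, and so defines a class $[\kappa]\in B(V)$ up to sign.
If $h=1$, these classes span $B(V)$, and $\dim B(V)=1+s_1(\ell)/12$.
\item If $h\geq2$, then $\kappa$ extends to a proper map $\widehat K_h\to X_0(V)$. On an open
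face $\prod K_{h_j}$ the curve has one component for each piece. These components define a
constant decomposition $V=\bigoplus V_j$, and the $j$-th component is described by a $V_j$-cell.
For a given face, every decomposition with summands of genera $h_j$ and every choice of
$V_j$-cells arise from some $\kappa$.
\item For a fixed $\kappa$, different ears give different planes, and different
quadrangulations give different unordered decompositions of $V$ into planes.
\end{enumerate}
\end{lem}

\noindent{\em Proof.} For $h=1$ the curves of our family are those with rectangular period
lattices. So the cells are the images in the modular curve $M(V)$ of the $SL(2,\Z)$-translates
of the imaginary axis. They are the edges of an ideal triangulation, and hence span $B(V)$.
The curve $M(V)$ is connected and non-compact, with Euler characteristic $-s_1(\ell)/12$. This
gives the dimension.

Let $h\geq2$. We use admissible double covers \cite{hm}. Near a point of $\widehat K_h$, choose
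parameters on $\overline{\mathcal M}_{0,2h+2}$ which smooth the nodes and are non-negative on
the associahedron. After adjoining their square roots, the double covers extend to a
holomorphic family of nodal curves. Since the diagonals are odd, the covers are branched at
the nodes. So they are stable of compact type, and the component over a $(2h_j+2)$-gon is the
double cover branched at its $2h_j+2$ special points. Taking the non-negative square roots
extends our family continuously near the given point of $\widehat K_h$.

In a family of curves of compact type, the first homology is a local system. Hence the level
structure extends, and conversely any level structure on a degenerate fibre comes from one on
the nearby fibres. The local extensions of $\kappa$ agree because $K_h$ is dense. On a face
having a diagonal which is not odd, the limiting stable curve has a non-separating node.
Since the associahedron is compact, the extended map is therefore proper. The preimage of
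$M(V)$ is $K_h$, so $\kappa$ is proper as well. This proves (1) and (2).

Consider the decomposition $V=V'\oplus V''$ given by an odd diagonal $ij$. The curves over the
arcs other than $i$ and $j$ persist in the degeneration. So the classes $c_m$ with $m$ strictly
on one side of the diagonal form a basis of $V'$, and those on the other side form a basis of
$V''$. The class $c_i$ lies in neither summand, since it pairs nontrivially with both $c_{i-1}$
and $c_{i+1}$. The same holds for $c_j$. In particular, the ear with vertices $i-1,i,i+1,i+2$
gives the plane $P=\langle c_i,c_{i+1}\rangle$, and $P$ contains no other $c_m$. Thus $P$
determines the ear.

Now suppose that quadrangulations $R$ and $R'$ give the same set of planes, and that $R$
contains the above ear. Then $P$ lies in one of the two summands given by each diagonal of
$R'$. So neither $i$ nor $i+1$ is an endpoint of a diagonal of $R'$, and $R'$ contains the same
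ear. On the face of this ear, $\kappa$ induces a $P^\perp$-cell. By continuity, the planes of
the remaining quadrilaterals can be computed from this cell. Hence $R=R'$ by induction on
$h$. $\Box$\\

\noindent{\em Proof of Theorem \ref{explicit}.} We will map $B(V)$ to a large direct sum in such
a way that every cell has few nonzero components.

Let $V$ have genus $h\geq2$, and let $P\subset V$ be a plane. Let $D_P\subset X_0(V)$ be the
locus of curves with exactly one node and with decomposition $P^\perp\oplus P$. It is closed in
the open subset $M(V)\cup D_P$ of $X_0(V)$. Forgetting the position of the node is a proper map
$D_P\to M(P^\perp)\times M(P)$. The boundary homomorphism, followed by the push-forward and the
K\"unneth projection, gives a map
$$\rho_P:B(V)\longrightarrow H^{BM}_{2h-2}(D_P)\longrightarrow B(P^\perp)\otimes B(P).$$

Let $\kappa$ be a $V$-cell. If $P$ is not the plane of an ear, then the preimage of
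$M(V)\cup D_P$ in $\widehat K_h$ is $K_h$, and so $\rho_P[\kappa]=0$. Otherwise, by Lemma
\ref{cells}, this preimage is a manifold whose boundary is a single face $K_{h-1}\times K_1$.
Since the boundary homomorphism is natural for proper maps,
$$\rho_P[\kappa]=\pm[\kappa']\otimes[\kappa''],$$
where $\kappa'$ and $\kappa''$ are the cells induced on this face.

Now let $V$ have genus $g$. For an ordered decomposition $(P_1,\ldots,P_g)$ of $V$ into planes,
apply $\rho_{P_g},\rho_{P_{g-1}},\ldots,\rho_{P_2}$ in turn, each time to the first factor. We
get a map
\begin{equation}\label{iterated}
B(V)\longrightarrow B(P_1)\otimes\cdots\otimes B(P_g).
\end{equation}
It vanishes on $[\kappa]$ unless there is a quadrangulation giving the planes $P_1,\ldots,P_g$
in which the quadrilaterals of $P_g,\ldots,P_2$ can be removed as ears in this order. If there
is one, then the image of $[\kappa]$ is, up to sign, the tensor product of the induced
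$P_i$-cells.

Let $\Sigma$ be the set of unordered decompositions of $V$ into planes. Distinguish one plane in
each $\sigma\in\Sigma$. Let $W_\sigma$ be the direct sum of the targets of (\ref{iterated}) over
the orderings of $\sigma$ in which the distinguished plane comes first. By (\ref{count}) and
Lemma \ref{cells},
$$|\Sigma|=\frac{s_g(\ell)}{g!\,s_1(\ell)^g},\qquad
\dim W_\sigma=(g-1)!\,\Bigl(1+\frac{s_1(\ell)}{12}\Bigr)^g.$$
The maps (\ref{iterated}) combine to a map $\rho:B(V)\to\bigoplus_\sigma W_\sigma$. For every
cell $\kappa$, the vector $\rho[\kappa]$ has a nonzero component in at most $F_g$ of the spaces
$W_\sigma$.

Choose a basis of each $W_\sigma$ consisting of tensor products of classes of cells, each
product belonging to a single ordering. Let $u$ be such a basis vector, belonging to
$(P_1,\ldots,P_g)$. Take a quadrangulation $R_0$ whose dual tree is a path. By Lemma
\ref{cells}\,(2), there is a cell $\kappa_u$ which induces on the successive quadrilaterals of
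$R_0$ the planes $P_1,\ldots,P_g$ and the cells occurring in $u$. By Lemma \ref{cells}\,(3), no
other quadrangulation gives $\sigma$. There is only one way to remove ears from $R_0$ so that
the quadrilateral of $P_1$ remains at the end. Hence the component of $\rho[\kappa_u]$ in
$W_\sigma$ is exactly $\pm u$.

We finish with the standard device of a random ordering. Choose a linear order on $\Sigma$
uniformly at random. Retain the basis vector $u\in W_\sigma$ if $\sigma$ is the largest index
at which $\rho[\kappa_u]$ has a nonzero component. The vectors $\rho[\kappa_u]$ with $u$
retained are linearly independent, as one sees by looking at the largest $\sigma$ occurring in a
linear relation. Each $u$ is retained with probability at least $1/F_g$. So for some order the
number of retained vectors is at least
$$\frac{1}{F_g}\sum_{\sigma\in\Sigma}\dim W_\sigma
=\frac{s_g(\ell)}{g\,F_g}\left(\frac1{12}+\frac1{s_1(\ell)}\right)^g.$$
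By (\ref{duality}), this proves the first inequality. The second one follows from
$gF_g<\binom{3g}{g}\leq(27/4)^g$. $\Box$

\begin{rem}\label{compare}{\em
Let us compare $s_g(\ell)/81^g$ with the lower bound in Theorem \ref{known}. If $\ell=p\geq11$
is prime, it is larger because $g(p^{2g}-1)>81^g$. If $\ell$ is composite and $p$ divides
$\ell$, then $s_g(\ell)/s_g(p)\geq s_g(2)$, so it suffices to check that
$g(4^g-1)s_g(2)>81^g$. For $g=2$ this reads $21600>6561$, and the left side is multiplied by
more than $81$ when $g$ increases by $1$. We claim no improvement for $\ell=2,3,5,7$.}
\end{rem}

\noindent{\em Proof of Theorem \ref{limit}.} Let $V=(\Z/\ell)^{2g}$. By (\ref{duality}), we have
to evaluate the spectral sequence (\ref{ss}) in total degree $2g-1$. In this proof a vector
space is called {\em negligible} if its dimension is $o(s_g(\ell))$.

The {\em shape} of a $V$-tree is the underlying tree together with the genera $g_v$ of the
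modules $V_v$. There are finitely many shapes, and they do not depend on $\ell$. By
(\ref{count}), each shape belongs to at most $s_g(\ell)/\prod_v s_{g_v}(\ell)$ trees. Combined
with Proposition \ref{vanishing}\,(1), this has the following consequence, which we use
repeatedly. Take a tensor product over the vertices of subquotients of the spaces
$H_c^*(X_{n(v)}(V_v))$, and sum it over the trees of a given shape. If one of the factors is
small, then the sum is negligible.

{\em The higher differentials.} The cohomology of $\overline{\mathcal M}_{0,n}$ is pure. So, by
Proposition \ref{vanishing}\,(1) and the K\"unneth formula, the graded pieces of $E_1^{q,p}$ of
weight different from $p$ are negligible. The image of a differential $d_r$ with $r\geq2$ is a
subquotient, as a mixed Hodge structure, both of some $E_1^{q,p}$ and of $E_1^{q+r,p-r+1}$.
Since $p\neq p-r+1$, all its weight graded pieces are negligible. It therefore suffices to
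evaluate $E_2$.

{\em The first page.} Suppose that $T$ has $k$ vertices of positive genus, $k'$ of them of genus
at least $3$, and $k_0$ vertices of genus $0$. Then it has $q=k+k_0-1$ edges. By Proposition
\ref{vanishing}\,(2), the contribution of its shape to $E_1^{q,p}$ is negligible unless
$p\geq 2g-k+k'$, that is, unless
$$p+q\geq 2g-1+k_0+k'.$$
Hence $E_1$ is negligible in total degrees less than $2g-1$. Consequently, up to
$o(s_g(\ell))$, the number $t_g(\ell)$ is the dimension of the kernel of $d_1$ in total degree
$2g-1$. In this degree only the trees with all vertices of genus $1$ or $2$ matter, and for them
only the K\"unneth component having degree $2g_v-1$ at each vertex.

Let $\Sigma'$ be the set of unordered decompositions $\sigma=\{V_1,\ldots,V_k\}$ of $V$ whose
summands have genera $g_i\in\{1,2\}$. For such a $\sigma$, number its members and put
$$A_\sigma=\prod_{i=1}^k A(V_i),\qquad
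U_\sigma=\bigotimes_{i=1}^k H_c^{2g_i-1}(A(V_i))\subset H_c^{2g-k}(A_\sigma).$$
If the set of nonzero labels of a $V$-tree $T$ is $\sigma$, the Torelli maps give a proper map
$X_T\to A_\sigma$. By Proposition \ref{vanishing}\,(3), it embeds $U_\sigma$ in
$H_c^{2g-k}(X_T)$. These embeddings commute with restriction from one such stratum to another.
The trees of this kind with no vertex of genus $0$, respectively with exactly one, are those
indexing $C_k^0$, respectively $C_k^1$. In this way we obtain subspaces
$$U_\sigma\otimes C_k^0\subset E_1^{k-1,\,2g-k},\qquad
U_\sigma\otimes C_k^1\subset E_1^{k,\,2g-k}.$$
By the previous paragraph and Proposition \ref{vanishing}\,(3), the quotient of the part of $E_1$
of total degree $2g-1$ by
$$E'=\bigoplus_{\sigma\in\Sigma'}U_\sigma\otimes C^0_{|\sigma|}$$
is negligible.

{\em The first differential.} Let $T$ be a tree occurring in $E'$, and let $T'/e=T$. Then either
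$e$ has an endpoint of genus $0$, or $T'$ is obtained by splitting a vertex of genus $2$ into two
vertices labelled by planes $P$ and $P'$. Accordingly, on $E'$ we write $d_1=d'+d''$. The two
terms take values in complementary summands of $E_1$, and $d'$ is the direct sum of the maps
$$1\otimes\partial:\ U_\sigma\otimes C^0_{|\sigma|}\longrightarrow U_\sigma\otimes C^1_{|\sigma|}.$$
For a tree $T'$ of the second kind, the map from $X_{T'}$ to the factor $A(P\oplus P')$ of
$A_\sigma$ passes through $A(P)\times A(P')$. So the component of $d''$ at $T'$ takes values in
the pullback of a tensor product one of whose factors is $H_c^3(A(P)\times A(P'))$. Each K\"unneth
component of this group involves $H_c^2$ of a modular curve, which is one-dimensional and hence
small. Therefore the image of $d''$ is negligible. By Lemma \ref{trees}, we conclude that
\begin{equation}\label{formula}
t_g(\ell)=\sum_{\sigma\in\Sigma'}(|\sigma|-1)!\,\dim U_\sigma+o(s_g(\ell)).
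\end{equation}

{\em The count.} A decomposition with $k$ summands has $k!$ orderings. So (\ref{formula}),
(\ref{count}) and Proposition \ref{vanishing}\,(3) give
$$\lim_{\ell\to\infty}\frac{t_g(\ell)}{s_g(\ell)}
=\sum_{k\geq1}\ \frac1k\sum_{\substack{g_1+\cdots+g_k=g\\ g_i\in\{1,2\}}}a_{g_1}\cdots a_{g_k}.$$
This is the coefficient of $x^g$ in $-\log(1-a_1x-a_2x^2)$. We have
$$1-\frac{x}{12}-\frac{x^2}{1440}=(1-\alpha_+x)(1-\alpha_-x),\qquad
\alpha_\pm=\frac{1\pm\sqrt{7/5}}{24}.$$
Hence the coefficient is $(\alpha_+^g+\alpha_-^g)/g=c_g$. $\Box$\\

\noindent{\em Proof of Theorem \ref{subgroups}.} Let $\Gamma_\ell$ be the image of $\Gamma$ in
$Sp(2g,\Z/\ell)$. The group $\Gamma$ acts on $\St_{Mod_g(\ell)}$ through $\Gamma_\ell$, and this
space is spanned by $m$ orbits. By Theorem \ref{explicit},
$$m\,|\Gamma_\ell|\geq t_g(\ell)>s_g(\ell)/81^g,$$
which is the first assertion. Letting $\ell$ run over the powers of a prime $p$, we see that the
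closure of the image of $\Gamma$ in $Sp(2g,\Z_p)$ has finite index. It is therefore open, and an
open subgroup is not contained in a proper algebraic subgroup. $\Box$

\begin{frem}{\em
The growth found here depends on the fact that all the groups $Mod_g(\ell)$ contain the Torelli
group. By the work of Gromov \cite{gr} and McMullen \cite{mc}, the $L^2$-Betti numbers of $Mod_g$
vanish outside degree $3g-3$. So for $g\geq3$, along a chain of normal subgroups of finite index
with trivial intersection, the top Betti number divided by the index tends to $0$. In contrast,
Theorems \ref{limit} and \ref{luck} show that the quotient of the Teichm\"uller space by the
Torelli group, viewed as a Galois covering of the moduli space of level $3$, has the positive
$L^2$-Betti number $s_g(3)\,c_g$ in degree $4g-5$. Our use of Theorem \ref{luck} gives no rate of
convergence in Theorem \ref{limit}, and we do not know the order of the error term.}
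\end{frem}

\begin{thebibliography}{99}

\bibitem{ar} D. Arapura, Euler characteristics of Koll\'ar-hyperbolic varieties, arXiv:2509.04607.

\bibitem{arn} V. I. Arnold, The cohomology ring of the colored braid group, {\em Math. Notes} 5 (1969).

\bibitem{bb} W. Baily, A. Borel, Compactification of arithmetic quotients of bounded symmetric
domains, {\em Ann. of Math.} 84 (1966).

\bibitem{bbd} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, {\em Ast\'erisque} 100 (1982).

\bibitem{bbm} J. Birman, N. Broaddus, W. Menasco, Finite rigid sets and homologically non-trivial
spheres in the curve complex of a surface, {\em J. Topol. Anal.} 7 (2015); arXiv:1311.7646.

\bibitem{bos} A. Borel, J.-P. Serre, Corners and arithmetic groups, {\em Comment. Math. Helv.} 48 (1973).

\bibitem{bbp} T. Brendle, N. Broaddus, A. Putman, The high-dimensional cohomology of the moduli
space of curves with level structures II: punctures and boundary, arXiv:2003.10913.

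\bibitem{bro} N. Broaddus, Homology of the curve complex and the Steinberg module of the mapping
class group, {\em Duke Math. J.} 161 (2012); arXiv:0711.0011.

\bibitem{cgp} M. Chan, S. Galatius, S. Payne, Tropical curves, graph complexes, and top weight
cohomology of $\mathcal M_g$, {\em J. Amer. Math. Soc.} 34 (2021).

\bibitem{cfp} T. Church, B. Farb, A. Putman, The rational cohomology of the mapping class group
vanishes in its virtual cohomological dimension, {\em Int. Math. Res. Not.} (2012).

\bibitem{de} P. Deligne, Th\'eorie de Hodge II, III, {\em Publ. Math. IH\'ES} 40 (1971), 44 (1974).

\bibitem{dev} S. Devadoss, Tessellations of moduli spaces and the mosaic operad,
{\em Contemp. Math.} 239 (1999).

\bibitem{dt} A. Domic, D. Toledo, The Gromov norm of the Kaehler class of symmetric domains,
{\em Math. Ann.} 276 (1987).

\bibitem{es} G. Elek, E. Szab\'o, Hyperlinearity, essentially free actions and $L^2$-invariants.
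The sofic property, {\em Math. Ann.} 332 (2005).

\bibitem{ey} P. Eyssidieux, Towards a $L^2$ cohomology theory for Hodge modules on infinite
covering spaces, arXiv:2203.06950.

\bibitem{fp} N. Fullarton, A. Putman, The high-dimensional cohomology of the moduli space of curves
with level structures, {\em J. Eur. Math. Soc.} 22 (2020); arXiv:1610.03768.

\bibitem{gri} P. Griffiths, Periods of integrals on algebraic manifolds III,
{\em Publ. Math. IH\'ES} 38 (1970).

\bibitem{gr} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory,
{\em J. Differential Geom.} 33 (1991).

\bibitem{har} G. Harder, A Gauss--Bonnet formula for discrete arithmetically defined groups,
{\em Ann. Sci. \'Ecole Norm. Sup.} 4 (1971).

\bibitem{ha} J. Harer, The virtual cohomological dimension of the mapping class group of an
orientable surface, {\em Invent. Math.} 84 (1986).

\bibitem{hm} J. Harris, D. Mumford, On the Kodaira dimension of the moduli space of curves,
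{\em Invent. Math.} 67 (1982).

\bibitem{ir} I. Irmer, Explicit generators of the Steinberg module of the mapping class group,
arXiv:2312.08721.

\bibitem{ij} N. Ivanov, L. Ji, Infinite topology of curve complexes and non-Poincar\'e duality of
Teichm\"uller modular groups, {\em Enseign. Math.} 54 (2008).

\bibitem{ls} R. Lee, R. Szczarba, On the homology and cohomology of congruence subgroups,
{\em Invent. Math.} 33 (1976).

\bibitem{lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues,
{\em Geom. Funct. Anal.} 4 (1994).

\bibitem{mc} C. McMullen, The moduli space of Riemann surfaces is K\"ahler hyperbolic,
{\em Ann. of Math.} 151 (2000).

\bibitem{mss} S. Morita, T. Sakasai, M. Suzuki, Abelianizations of derivation Lie algebras of the
free associative algebra and the free Lie algebra, {\em Duke Math. J.} 162 (2013).

\bibitem{pe} D. Petersen, A spectral sequence for stratified spaces and configuration spaces of
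points, {\em Geom. Topol.} 21 (2017).

\bibitem{re} E. Reinecke, The cohomology of the moduli space of curves at infinite level,
arXiv:1911.07392.

\end{thebibliography}

\end{document}
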